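\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\HF}{\widehat{\mathrm{HF}}}
\newcommand{\HFK}{\widehat{\mathrm{HFK}}}
\newcommand{\SFH}{\mathrm{SFH}}
\newcommand{\Supp}{\operatorname{Supp}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Finiteness of $L$-spaces of bounded volume]
{Bordered Floer homology and finiteness of $L$-spaces of bounded volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Floer homology, $L$-space, Dehn filling, linking form}

\begin{abstract}
We show that for every square-free $d$ and every $V$ there are only finitely many
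hyperbolic $L$-spaces with first homology of order $d$ and volume at most $V$. More
generally, in an infinite family of hyperbolic $L$-spaces with bounded volume and bounded
homology, almost every member has a non-zero class of self-linking zero. Such families do
exist. The main tool is a description of the bordered Floer invariant of a manifold with
several boundary tori as a complex of sheaves on a product of nodal curves.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Background and the main results}
Floer homology is taken over $\F=\Z/2\Z$. A rational homology sphere $Y$ is an
\emph{$L$-space} if $\dim\HF(Y)=|H_1(Y;\Z)|$. Ozsv\'ath and Szab\'o conjectured that
$S^3$ and the Poincar\'e sphere are the only irreducible $L$-spaces with $H_1=0$.
Eftekhary \cite{Ef} proved that such a manifold contains no incompressible torus. The
Seifert fibered case is known \cite{Ru}, so his theorem reduces the conjecture to
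hyperbolic manifolds. Hanselman, Rasmussen and Watson \cite{HRW1} later excluded
incompressible tori whenever $|H_1|\leq 4$.

The conjecture is the first case of a broader question: how many $L$-spaces have first
homology of a given order? For strong $L$-spaces the number is finite \cite{GL}. In
general it may be infinite, even among hyperbolic manifolds of bounded volume. Indeed,
there are hyperbolic knots in $S^1\times S^2$ with lens space surgeries \cite{BBL}. All
integral surgeries on such a knot are $L$-spaces \cite{RR}, and they all have
$|H_1|=w^2$, where $w$ is the winding number. We show that the square in this example is
unavoidable.

Call a rational homology sphere \emph{anisotropic} if no non-zero class in its first
homology has self-linking $0\in\mathbb{Q}/\Z$. The linking form is non-degenerate, so a
class of order $w$ and self-linking zero forces $w^2$ to divide $|H_1|$. Hence $Y$ is
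anisotropic whenever $|H_1(Y)|$ is square-free.

\begin{thm}\label{thm:main}
For all $d$ and $V$ there are only finitely many anisotropic hyperbolic $L$-spaces $Y$
with $|H_1(Y;\Z)|=d$ and $\mathrm{vol}(Y)\leq V$. In particular, if $d$ is square-free,
only finitely many hyperbolic $L$-spaces of volume at most $V$ have first homology of
order $d$.
\end{thm}

The theorem is not effective, and it does not settle the conjecture of Ozsv\'ath and
Szab\'o. For $d=1$ it says that only finitely many counterexamples can lie below any
volume bound. We deduce it from a statement about Dehn filling. From now on $M$ is a
compact oriented three-manifold with boundary tori $T_1,\dots,T_k$, whose interior is
hyperbolic of finite volume. We refer to the indices $1,\dots,k$ as \emph{cusps}.

\begin{thm}\label{thm:filling}
Given $M$ and $d$, one can exclude finitely many slopes on each $T_i$ so that no
remaining filling $M(\mu_1,\dots,\mu_k)$ is an anisotropic $L$-space with $|H_1|=d$.
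\end{thm}

For $k=1$ this follows from the description of $L$-space slopes in \cite{RR,HRW1}. With
several cusps, the effect of a long slope on one cusp may be undone by long slopes on the
others. For example, $(1/n,-1/n)$-surgery on two parallel copies of a knot in $S^3$ always
gives $S^3$. One has to show that a hyperbolic manifold cannot imitate this annulus well
enough to produce $L$-spaces.

\subsection{Bordered Floer homology for several boundary tori}
The proof has two parts. In Section~\ref{sec:foliation} we construct a taut foliation on
a long filling with bounded homology, unless the cores have pairwise linking number zero
and rational longitudes of bounded length. The construction is in the tradition of
Roberts \cite{Ro}, Li and Roberts \cite{LR}, and Kalelkar and Roberts \cite{KaR}, who
perturb the boundary slope of a fixed surface. Here the surfaces vary and the estimate
has to be uniform. The remaining case is the following theorem.

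\begin{thm}\label{thm:split}
Suppose that each $T_i$ has a slope $\lambda_i$ which is null-homologous in $M$. Given
$d$, a filling $M(\mu_1,\dots,\mu_k)$ with $1\leq|\mu_i\cdot\lambda_i|\leq d$ for all $i$
is not an $L$-space if all the $\mu_i$ are sufficiently long.
\end{thm}

No assumption is made on $M(\lambda_1,\dots,\lambda_k)$. The difficult case is when this
manifold contains non-separating spheres. Its twisted Floer homology then vanishes
\cite{Ni}, the ranks of the nearby fillings may stay bounded, and such spheres also
obstruct the deformation of foliations; see Massoni and Zung \cite{MZ}.

To prove Theorem~\ref{thm:split} we combine bordered Floer homology \cite{LOT,Za} with
the mirror symmetry theorem of Lekili and Polishchuk \cite{LP}. This turns the bordered
invariant of $M$ into a complex of sheaves $E$ on $C^k$, where $C$ is a cycle of
projective lines. Long fillings correspond to large twists of $E$, of arbitrary signs,
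and the support of $E$ is governed by the Thurston norm (Section~\ref{sec:sheaf}). In
Sections~\ref{sec:negligible} and~\ref{sec:induction} we show that if the ranks stay
bounded, then a summand supported at a node splits off. Section~\ref{sec:end} shows that
this cannot happen in an $L$-space.

\smallskip
\noindent\emph{Convention.} We argue with sequences of fillings and suppress the index.
A non-principal ultrafilter on the indices is fixed, and all assertions are meant for
almost all indices. Thus a sequence of integers is either constant or \emph{unbounded},
meaning that its absolute value tends to infinity.

\section{Taut foliations from surfaces with long boundary}\label{sec:foliation}
Let $Y=M(\mu_1,\dots,\mu_k)$ be a sequence of fillings with every $\mu_i$ unbounded and
$|H_1(Y)|=d$. Define $\psi_i\in H_2(M,\partial M)$ by $\psi_i\cdot\mu_i=d$ and
$\psi_i\cdot\mu_j=0$ for $j\neq i$. Then
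\[
\partial\psi_i=\sigma_i+\sum_{j\neq i}\ell_{ij}\mu_j,\qquad \sigma_i\in H_1(T_i).
\]
Up to sign, $\ell_{ij}/d=\ell_{ji}/d$ is the rational linking number of two cores.

\begin{prop}\label{prop:foliation}
If some $\sigma_i$ is unbounded, or some $\ell_{ij}$ is non-zero, then $Y$ has a
co-oriented taut foliation. In particular, $Y$ is not an $L$-space.
\end{prop}

The last assertion follows from the first by \cite{OS1,Bo,KR}, after smoothing the leaves
\cite{Ca}. The rest of this section proves the first.

\subsection{Handles near the boundary}
If some $\sigma_i$ is unbounded, put $I=\{i\}$. Otherwise put $I=\{i,j\}$, where
$\ell_{ij}\neq0$. Let $X$ be the hyperbolic manifold obtained by filling the cusps outside
$I$. Let $F\subset X$ be an incompressible norm-minimizing surface in the class
$\sum_{i\in I}\psi_i$, with coherently oriented boundary and no closed components. For
$i\in I$ the class of $F\cap T_i$ is unbounded and meets $\mu_i$ algebraically $d$ times.
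It therefore consists of at most $d$ parallel curves of unbounded length.

Isotope $F$ to meet the filling solid tori in as few meridian disks as possible, and let
$S=F\cap M$. This surface is essential in $M$, and each of its boundary curves has
unbounded length.

Since $M$ is hyperbolic, there are finitely many incompressible branched surfaces in $M$
which carry all two-sided essential surfaces with positive weights, and which carry only
surfaces of negative Euler characteristic \cite{FO,Oe}. Their boundary train tracks are
orientable \cite{Hat}. We may thus assume that $S$ is carried by one fixed such branched
surface $B$. Triangulate $B$ with the branch locus in the one-skeleton, and pull the
triangulation back to $S$. For a triangle or boundary edge $x$ of $S$, let $D_r(x)$ be
the union of the triangles within distance $r$ of $x$ in the dual graph.

\begin{lem}\label{lem:handle}
There is a constant $R$ such that every $D_R(x)$ contains a one-holed torus.
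\end{lem}
\begin{proof}
Number the sheets of $S$ over each triangle of $B$ in order. Crossing an edge changes
this number by a map $m\mapsto\pm m+c$, where $c$ belongs to a list of bounded length.
Hence the number $|D_r(x)|$ of triangles is bounded by a fixed polynomial in $r$. Given
$\epsilon>0$, there is thus $r\leq R(\epsilon)$ with
$|D_{r+1}(x)|\leq(1+\epsilon)|D_r(x)|$. The frontier of $D=D_r(x)$ in $S$ then has at most
$3\epsilon|D|$ edges.

The multiplicities of $D$ over the triangles of $B$, divided by $|D|$, satisfy the branch
equations up to $O(\epsilon)$. The Euler characteristic is a linear function of the
weights. On the compact rational polytope of normalized non-negative solutions it is at
most $-3c_0$, for some $c_0>0$. So for small $\epsilon$ the surface $D$, with its pinched
vertices separated, has $\chi(D)\leq-2c_0|D|$. Since $|D|$ is bounded, $D$ contains no
whole component of $\partial S$. It therefore has at most $3\epsilon|D|\leq c_0|D|$
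boundary components, and its genus is positive.
\end{proof}

For each edge $x$ of $\partial F$, choose a one-holed torus $P_x\subset D_R(x)$ which
meets $\partial S$ in a single arc inside $x$. Call $x$ \emph{good} if the next sheet of
$S$ on the positive side runs parallel to $D_R(x)$ in the fibered neighborhood of $B$. It
then contains an edge $x^+$ and a copy $P_x^+\subset D_R(x^+)$ of $P_x$, and the two
copies cobound a product in the complement of $F$. As the boundary train track is
orientable, this product arrives at $P_x^+$ from the negative side.

Only boundedly many triangles of $S$ are outermost, or separate from a neighboring sheet
at the branch locus. So all but boundedly many edges of $\partial F$ are good. The map
$x\mapsto x^+$ is injective, and its domain is a union of boundedly many arcs on which it
is a translation.

\begin{lem}\label{lem:choice}
There are sets $\mathcal X$ and $\mathcal Y$ of good edges of $\partial F$ such that:
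\begin{enumerate}
\item the surfaces $P_x\cup P_x^+$, for $x\in\mathcal X$, and $P_y$, for
$y\in\mathcal Y$, are pairwise disjoint;
\item every arc of $\partial F$ of a certain bounded length meets $\mathcal X$,
$\mathcal Y$ and $\{x^+\mid x\in\mathcal X\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Cut $\partial F$ into arcs with between $m$ and $2m$ edges. We want to choose two good
edges from each arc, one for $\mathcal X$ and one for $\mathcal Y$. A choice conflicts
with at most $\Delta$ other choices in the sense of (1), where $\Delta$ depends only on
$R$. A graph of degree at most $\Delta$, whose vertices are partitioned into classes of
size at least $2\Delta$, has an independent set meeting every class \cite{Hax}. So a large
constant $m$ will do. Property (2) follows from the description of $x\mapsto x^+$.
\end{proof}

\subsection{Changing the boundary slope}
Thicken $F$ to $F\times[0,3]$. The rest of $X$ is a taut sutured manifold $X_0$, and the
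products between $P_x$ and $P_x^+$, for $x\in\mathcal X$, are split off from it by product
disks. By Gabai's theorem \cite{Ga}, $X_0$ has a taut foliation which restricts to the
product foliation on these pieces and has no Reeb components on the sutures. Extend it by
the product foliation of $F\times[0,3]$.

We now have disjoint \emph{boxes}
\[
\mathfrak a_x=(P_x\times[2,3])\cup(\text{the product})\cup(P_x^+\times[0,1]),\qquad
\mathfrak b_y=P_y\times[\tfrac12,\tfrac52].
\]
Each is a one-holed torus times an interval, foliated as a product, and meets
$\partial X$ in a rectangle which we call a \emph{window}. Every leaf on $\partial X$
passes through the interior of a window on each turn around the torus.

Every increasing homeomorphism of an interval is a commutator. We may therefore replace
the foliation of a box by a suspension, without changing it on the frontier of the box,
so that the holonomy across the window is any prescribed increasing homeomorphism. We
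claim that these homeomorphisms can be chosen so that $T_i$ is foliated by circles of
slope $\mu=\mu_i$, for each $i\in I$.

Extend the horizontal sides of the windows along leaves until they hit other windows. This
cuts the complement of the windows into foliated rectangles. Let $\Gamma$ be the directed
graph whose vertices are the windows in $T_i$ and whose edges are these rectangles. A
directed path may pass from an $\mathfrak a$-window to a $\mathfrak b$-window, or back, at
either of the heights $3/4$ and $9/4$. Hence $\Gamma$ is strongly connected.

It suffices to find a strictly positive circulation on $\Gamma$ with homology class
$\pm\mu$. Indeed, give each rectangle a non-atomic transverse measure of full support and
of the prescribed mass, and choose the homeomorphisms to match the measures on the two
sides of each window. The resulting foliation of $T_i$ has an invariant measure of full
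support and class $\pm\mu$, so all its leaves are circles of slope $\mu$.

One directed cycle is a component $\sigma$ of $F\cap T_i$. Another is obtained as
follows. Leave an $\mathfrak a$-window at height $3/4$, go to the next
$\mathfrak b$-window, leave it at height $9/4$, go to the next $\mathfrak a$-window, and
repeat until the path closes up. By Lemma~\ref{lem:choice} each round has bounded length,
and it crosses $F$ once. So the class of this cycle is a positive multiple of a bounded
vector $v_+\in H_1(T_i;\mathbb R)$ with $F\cdot v_+=1$. Exchanging the two heights gives a
bounded vector $v_-$ with $F\cdot v_-=-1$.

The vectors $\mu-dv_+$ and $-\mu-dv_-$ are real multiples of $\sigma$. Each is unbounded
and their sum is bounded, so one of them is a positive multiple of $\sigma$. Thus $\mu$
or $-\mu$ lies in the interior of the cone of classes of non-negative circulations. A
strongly connected graph has a strictly positive circulation, so every interior class is
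represented by one. This proves the claim.

The new foliation extends over $Y$ by meridian disks. A leaf which enters the interior of
a box reaches its window. So every leaf either meets a core, or is an unchanged leaf of
Gabai's foliation in the interior of $X$. In both cases it meets a closed transversal.
Closed surfaces in $Y$ separate, so no leaf is compact, and the foliation is taut. This
proves Proposition~\ref{prop:foliation}.

\section{The bordered invariant as a complex of sheaves}\label{sec:sheaf}
In the next three sections we assume that $\lambda_i=\partial F_i$ for classes
$F_i\in H_2(M,\partial M)$, $i=1,\dots,k$. These classes form a basis.

\subsection{Ungraded complexes}
All complexes are ungraded. For a quasi-projective scheme $X$ over $\F$, let $\cD(X)$ be
the thick subcategory generated by vector bundles in the derived category of
quasi-coherent sheaves with a differential. These are the compact objects, and they are
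preserved by push-forward along flat projective maps. All functors are derived, and $H$
denotes total hypercohomology. The support of $G\in\cD(X)$ is the closed set of scheme
points at which its fiber is non-zero; it is also the support of its homology sheaf. We
use three standard facts; see \cite{Ne} for the first two.

\begin{itemize}
\item[(P1)] Let $g$ be a section of a line bundle. A morphism defined on $\{g\neq0\}$
extends to $X$ after multiplication by a power of $g$. If $g$ vanishes on $\Supp G$, then
a power of $g$ acts on $G$ by zero.
\item[(P2)] If an object $G$ on an open subset of $X$ has support in a closed set
$\Omega\subset X$, then $G\oplus G$ extends to an object supported in $\Omega$.
\item[(P3)] If $G$ is supported in the reduced subscheme $\Omega$ with ideal $\mathcal I$,
then $G\to G\otimes\cO/\mathcal I^N$ splits for large $N$.
\end{itemize}
For (P3), note that by (P1) the map $G\to G\otimes K$ splits for the Koszul complex $K$ on
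high powers of equations of $\Omega$, and that $\cO\to K$ factors through some
$\cO/\mathcal I^N$.

\begin{lem}\label{lem:periodic}
If $G$ is supported in $\Omega$ and the line bundle $A$ is trivial on $\Omega$, then
$G\otimes A^Q\cong G$ for some power $Q$ of $2$.
\end{lem}
\begin{proof}
For $Q\geq N$, the $Q$-th powers of local lifts of a trivialization glue to a
trivialization of $A^Q$ modulo $\mathcal I^N$. Using (P3) we obtain a map
\[
G\otimes A^Q\to G\otimes A^Q\otimes\cO/\mathcal I^N\cong G\otimes\cO/\mathcal I^N\to G.
\]
Near each point of $\Omega$ it is multiplication by a local trivialization of $A^Q$.
\end{proof}

\subsection{The complex $E$}
Let $C$ be a cycle of $r$ projective lines, where $r$ is large and divisible by $d!$. The
lines have \emph{levels} $h\in\Z/r\Z$ and a coordinate $t$. The point $t=\infty$ at level
$h$ is glued to the point $t=0$ at level $h+1$, and this node has level $h+\frac12$. The
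bundle $\cO(1)$ has degree one on each line. We take a copy $C_i$ of $C$ for each cusp,
and write $C^S=\prod_{i\in S}C_i$.

Suppose that a set $Z$ of cusps has been filled along slopes $\alpha_i$ with
$1\leq|\alpha_i\cdot\lambda_i|\leq d$. Let $q$ be a point of the product of the remaining
$C_i$. It has a level vector $h(q)$, a set $J(q)$ of coordinates which are not nodes, and
non-zero values $t_j$ in its residue field for $j\in J(q)$. Let $W(q)$ be obtained by also
filling each $j\in J(q)$ along $\lambda_j$. Put two sutures of slope $\lambda_i$ on each
remaining torus. The classes $F_i$, $i\notin Z$, give a basis of
$H_2(W(q),\partial W(q))$, and we define a character by
\[
\rho_q\Big(\sum_i c_iF_i\Big)=\prod_{j\in J(q)}t_j^{c_j}.
\]
The twisted group $\SFH(W(q);\rho_q)$, which means $\HF$ when $W(q)$ is closed, has
Alexander gradings $h_i=\frac12\langle c_1,F_i\rangle$. Reversing the orientation of $F_i$
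replaces $(h_i,t_i)$ by $(-h_i,t_i^{-1})$.

\begin{prop}\label{prop:model}
There is an object $E\in\cD(C^k)$, and for each slope $\alpha$ as above a non-zero vector
bundle $\cV_\alpha$ on $C$, with the following properties. Let $E^Z$ be the push-forward
of $E\otimes\bigotimes_{i\in Z}\cV_{\alpha_i}$ along $C^Z$.
\begin{enumerate}
\item A Dehn twist of $\alpha$ along $\lambda$ tensors $\cV_\alpha$ with $\cO(\pm1)$.
\item The fiber of $E^Z$ at $q$ is a sum of copies of $\SFH(W(q);\rho_q)$ in Alexander
grading $h(q)$. The number of copies is between $1$ and $2^{k}$.
\item If only one cusp is unfilled, then $E^Z$ represents the pairing with $2^{k-1}$ copies
of the immersed multicurve \cite{HRW1} of the filled manifold.
\end{enumerate}
\end{prop}
\begin{proof}
Parametrize each $T_i$ by the standard arc diagram of the torus. The bordered sutured
invariant of $M$ \cite{Za} is a finite-dimensional module over the $k$-th tensor power of
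the torus algebra. Thus it is a functor $\Phi$ of $k$ objects of the partially wrapped
Fukaya category of the punctured torus with one stop. By the pairing theorem, a simple
closed curve in the $i$-th slot performs a Dehn filling, a local system on it twists the
coefficients, and an arc places two sutures parallel to it. A filled cusp leaves a
puncture, and extra punctures contribute tensor factors $\F^2$. The Alexander gradings
modulo $r$ lift $\Phi$, in each slot, to the $r$-fold cyclic cover to which $\lambda_i$
lifts. These gradings are bounded by the Thurston norm of $M$. We take $r$ so large that
they all lie in $(-r/4,r/4)$, and treat levels as real numbers.

A boundary-parallel arc produces two concentric inessential sutures, and is therefore
sent to zero. So $\Phi$ descends to the quotient by these arcs, which is the wrapped
category \cite{HKK}. By \cite[Theorem B]{LP}, the wrapped category of the $r$-punctured
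torus is $D^b\mathrm{Coh}(C)$. Under this equivalence the lifts of $\lambda$ with rank one
local systems are the smooth points, and the arcs parallel to $\lambda$ are the nodes. The
preimage of $\alpha$ is a sum $\cV_\alpha$ of line bundles, and the Dehn twist acts as in
(1). All three assertions follow once we show that $\Phi=H(E\otimes\,\cdot\,)$ for some
$E\in\cD(C^k)$.

The wrapped category is homologically smooth and $\Phi$ has finite-dimensional values.
Hence $\Phi=\mathrm{Hom}(E',\cdot)$, where $E'$ is built from coherent sheaves by ungraded
cones and summands. A smoothing of the nodes of $C_i$ defines a natural operator $\theta_i$
of degree two, and the iterated cone of $\theta_1,\dots,\theta_k$ on a coherent sheaf is
perfect \cite{Ei}. On an arc, $\theta_i$ is a combination of the chords which run once
around a puncture. So on the value of $\Phi$ at a product of arcs, which is a sutured
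Floer group of $M$, it preserves $\mathrm{Spin}^c$ structures and shifts the relative
Maslov grading by two. This grading is $\Z$-valued, since $H_2(M;\mathbb Q)$ is spanned by
the boundary tori. Thus $\theta_i$ is nilpotent there.

Arcs generate the category, so $\theta_i$ is nilpotent on $\Phi(E')=\mathrm{End}(E')$.
Hence $E'$ is a summand of the iterated cone of high powers of the $\theta_i$ on $E'$, and
so lies in $\cD(C^k)$. Let $E$ be its dual.
\end{proof}

Write $x_W$ for the Thurston norm of $W$, and $\psi\cdot h=\sum c_ih_i$ for
$\psi=\sum c_iF_i$. The support of $E^Z$ is controlled by the following known facts.

\begin{prop}\label{prop:norm}
Let $W=W(q)$ and $\rho=\rho_q$. If some $\lambda_i\subset\partial W$ bounds a disk, or if
$\rho$ is non-trivial on an embedded sphere, then $\SFH(W;\rho)=0$. Otherwise the group is
non-zero, and for every $\psi$ the maximum of $2\psi\cdot h$ over its non-zero Alexander
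gradings is $x_W(\psi)$.
\end{prop}
\begin{proof}
A solid torus with meridional sutures has zero Floer homology, and so does
$S^1\times S^2$ with a non-trivial character. By the K\"unneth formula it remains to treat
the irreducible summands. For those with boundary, the statement is the detection of the
norm by surface decompositions \cite{Ju}, \cite[Section 7]{FJR}. The proof ends at a
product sutured manifold and applies to any rank one coefficients. For closed summands,
use the adjunction inequality and the non-vanishing theorem for generic coefficients
\cite{OS1}, \cite[Section 3]{Ni}. Specializing the coefficients can only increase the rank
in each grading.
\end{proof}

\section{Complexes with bounded cohomology}\label{sec:negligible}
\subsection{Localization}
Let $T$ be a set of cusps, let $n=(n_i)_{i\in T}$ be a sequence of integer vectors, and
let $G\in\cD(C^T)$ be fixed. For $S\subset T$, let $G_S$ be the push-forward of
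$G\otimes\cO(n)$ to $C^S$. This is a sequence of objects.

\begin{defn}
We call $G$ \emph{negligible} at $p\in C^S$ if there is a fixed section $g$ of a line
bundle $A$ on $C^S$, with $g(p)\neq0$, such that
\[
g^2\colon H(G_S\otimes A^{-1})\longrightarrow H(G_S\otimes A)
\]
has bounded rank. We call $G$ \emph{null} at $p$ if, for some such $g$, the morphism
$g\colon G_S\to G_S\otimes A$ is zero.
\end{defn}

If $G$ is negligible at $p$, it is negligible at every generization of $p$ and at every
point lying over $p$ in a larger product. By (P1), $G$ is null at every point outside the
image of its support.

Both properties are \emph{local}: they pass to any $G'$ which, over a neighborhood of $p$,
is a summand of a finite sum of copies of $G$. Indeed, by (P1) the inclusion and the
projection extend after multiplication by a section $g_0$ with $g_0(p)\neq0$, and we may
arrange that their composite is $g_0^2$. We then replace $g$ by $gg_0^2$.

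\begin{lem}\label{lem:cone}
Suppose that $G$ is negligible at $p\in C^S$. Let $f$ be a section of a line bundle on
$C^S$, and suppose that $G$ is null at every generization of $p$ at which $f\neq0$. Then
for large $N$ the cone $K$ of $f^N$ on $G$ is negligible at $p$, and
$K_S\cong G_S\oplus G_S$ near $p$.
\end{lem}
\begin{proof}
The germs of the sections which act by zero on $G_S$ generate an ideal of the local ring
at $p$. By hypothesis, every prime containing this ideal contains $f$. So $gf^N$ acts by
zero on $G_S$, for some fixed $N$ and $g$ with $g(p)\neq0$. This gives the splitting. It
also shows, by the exact triangle of the cone, that multiplication by $g$ on $K_S$ is a
sum of two maps, each factoring through the tensor product of $G_S$ with a fixed line
bundle. By locality these two twists of $G$ are negligible at $p$, with a common section
$g_1$. Then $gg_1$ serves for $K$.
\end{proof}

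\subsection{Toric components}
The next lemma is our source of unbounded rank. It puts no condition on the signs or on
the relative sizes of the $n_j$.

\begin{lem}\label{lem:growth}
Let $p\in C^T$ be the generic point of an irreducible component $\Omega$ of $\Supp G$,
with $J=J(p)\neq\emptyset$. Suppose that its residue field is $\F(u_1,\dots,u_e)$ and that
$t_j=u^{v_j}$ for $j\in J$, where the $v_j\in\Z^e$ are non-zero and pairwise
non-proportional. If $n_j$ is unbounded for all $j\in J$, then $G$ is not negligible at
$p$.
\end{lem}
\begin{proof}
Suppose otherwise. We first reduce to a structure sheaf. By (P2) we may assume that
$\Supp G=\Omega$. By Lemma~\ref{lem:periodic} we may make $n_i$ constant for $i\notin J$,
and then push forward to $C^J$. Let $X\cong(\mathbb P^1)^J$ be the component of $C^J$
containing $p$. The sheaves $\cO_X$ and $\cO$ agree near $p$, so the locality argument
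shows that $G|_X$ is negligible at $p$.

Write $n=n^0+Qn'$, where $Q$ is a large power of $2$ and $n^0$ is constant. Let $G'$ be
the push-forward of $G|_X\otimes\cO(n^0)$ under the $Q$-th power Frobenius map. By the
projection formula, $G'$ is negligible at $p$ for the sequence $n'$. By (P3) it is a
summand of a complex of $\cO_\Omega$-modules. It is non-zero at $p$, so it has
$\cO_\Omega$ as a summand near $p$. Let $\widetilde\Omega\to\Omega$ be a smooth projective
toric resolution. Using locality again, and renaming $n'$ as $n$, we find a line bundle
$A$ on $\widetilde\Omega$ and a non-zero section $g$ for which
\begin{equation}\label{eq:toric}
g^2\colon H(\widetilde\Omega,\cO(n)\otimes A^{-1})\longrightarrow
H(\widetilde\Omega,\cO(n)\otimes A)
\end{equation}
has bounded rank.

Write $\cO(n)=\cO(\sum a_\xi D_\xi)$, where $\xi$ runs over the primitive generators of
the rays of the fan and $a_\xi=\sum_jn_j\max(0,-\langle v_j,\xi\rangle)$. The cohomology
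of weight $w\in\Z^e$ depends only on which of the inequalities
$\langle w,\xi\rangle+a_\xi\geq0$ hold \cite[Section 3.5]{Fu}. Call the corresponding
hyperplanes \emph{walls}. We claim that the cohomology is non-zero at all weights in a
ball of unbounded radius.

We use induction on $e$, the case $e=0$ being trivial. The functions
$|\langle v_j,\cdot\rangle|$ are linearly independent. They are linear on the cones cut
out by the hyperplanes $v_j^\perp$, so a combination of them is determined by its values
on the rays of this arrangement. Hence for one such ray $\xi$,
\[
a_\xi+a_{-\xi}=\sum_jn_j|\langle v_j,\xi\rangle|
\]
is unbounded. The $v_j$ orthogonal to $\xi$ span $\xi^\perp$. By induction, the wall of
$\xi$ contains an $(e-1)$-dimensional ball of unbounded radius on which
$H(D_\xi,\cO(n))$ is non-zero. The wall of $-\xi$ is at unbounded distance from it, and
the other walls are transverse to it. So we can choose a weight in this ball at unbounded
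distance from all other walls. The sequence
$0\to\cO(n)(-D_\xi)\to\cO(n)\to\cO(n)|_{D_\xi}\to0$ shows that the cohomology is non-zero
on at least one side of the wall there. This proves the claim.

Shrink the ball so that it is at unbounded distance from every wall. For each weight in
it, multiplication by a monomial section of $A^2$ is an isomorphism between the
corresponding non-zero weight spaces in \eqref{eq:toric}. So a monomial has unbounded
rank. The torus action degenerates $g^2$ to a monomial, and rank is lower semicontinuous.
Hence \eqref{eq:toric} has unbounded rank, a contradiction.
\end{proof}

\section{Splitting off a summand at a node}\label{sec:induction}
Consider a sequence of fillings with each $\mu_i$ unbounded and
$1\leq|\mu_i\cdot\lambda_i|\leq d$. Then $\cV_{\mu_i}=\cV_i\otimes\cO(n_i)$, with $\cV_i$
fixed and $n_i$ unbounded. We absorb the $\cV_i$ into $E$, which does not change supports.
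We shall treat the cusps a few at a time. The manifolds met on the way need not be
hyperbolic, and the following definition records what remains true of them.

\subsection{Stages}
A \emph{stage} consists of
\begin{itemize}
\item a partition $Z\sqcup S\sqcup L$ of the cusps, with $S$ ordered;
\item a point $p\in C^S$, with $J=J(p)$;
\item a sequence $n$ which is constant on $Z$ and unbounded on $J\cup L$;
\item an object $G=E^Z\otimes P$, where $P\in\cD(C^S)$ and $Z$ is filled according to $n$.
\end{itemize}
Let $W$ be $M$ filled along $Z$ and along $\lambda_j$ for $j\in J$. Let $\Sigma$ be the
fiber of $\Supp E^Z$ over $p$. It is a closed subset of $C^L$ over the residue field of
$p$.

Suppose that an annulus in $W$ joins $\lambda_l$ to $\lambda_m$, for distinct $l,m\in L$.
Its class is $F_l\pm F_m+\sum_{j\in J}c_jF_j$. For $q\in\Sigma$ this class has norm zero in
$W(q)$, and it is a sphere if both cusps are filled. So Proposition~\ref{prop:norm} gives
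\begin{equation}\label{eq:graph}
h_l\pm h_m=\text{constant},\qquad t_l\,t_m^{\pm1}=\tau
\end{equation}
on $\Sigma$, where $\tau$ is a monomial in the $t_j$, $j\in J$. In particular, the $l$-th
coordinate of a point of $\Sigma$ determines its $m$-th coordinate. A \emph{chain} of such
annuli, through cusps of $L$, gives relations of the same form between its two ends. Call
the chain \emph{pure} if the resulting $\tau$ equals $1$. We consider five conditions.

\begin{itemize}
\item[(S1)] $p\in\Supp P$, and no proper generization of $p$ is in the image of $\Supp G$.
\item[(S2)] No point in the image of $\Supp E^Z$ has the same $J$ and the same $t_j$ as
$p$, and a lexicographically larger level vector.
\item[(S3)] The residue field of $p$ is $\F(u_1,\dots,u_e)$, and $t_j=u^{v_j}$ for
non-zero, pairwise non-proportional $v_j$.
\item[(S4)] No two distinct cusps of $L$ are joined by a pure chain.
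\item[(S5)] $\Sigma\neq\emptyset$, and no $\lambda_m$ with $m\in L$ bounds a disk in $W$.
\end{itemize}
Below, $\psi_S$ denotes a combination of the $F_i$, $i\in S$, whose coefficients are
positive, rapidly decreasing, and much larger than any other coefficients in use.

\begin{lem}\label{lem:freeze}
A stage satisfying {\rm(S1)--(S3)} can be changed into one satisfying {\rm(S1)--(S4)} by
altering $n$ on $L$ and moving some cusps from $L$ to $Z$. This does not affect whether
$G$ is negligible, or null, at $p$ or at a point of $C^{S\cup\{m\}}$ over $p$, where $m$
is any cusp which remains in $L$.
\end{lem}
\begin{proof}
Let $l$ and $m$ be joined by a pure chain. In the relevant range of levels,
\eqref{eq:graph} defines a chain of projective lines $\Omega\subset C_l\times C_m$ on which
$\cO(1,-1)$ is trivial. By (S1), $\Supp G$ projects into $\Omega$ over a neighborhood of
$p$. By locality, (P2) and Lemma~\ref{lem:periodic}, we may add to $(n_l,n_m)$ any sequence
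of multiples of $(Q,-Q)$ without affecting the stated properties. Make $n_l$ constant in
this way and move $l$ to $Z$. If $n_m$ has become constant, move $m$ to $Z$ too. The
support of a push-forward lies in the image of the support, so (S1)--(S3) persist. Repeat
as long as a pure chain exists.
\end{proof}

\begin{lem}\label{lem:nodes}
Assume {\rm(S2)} and {\rm(S5)}, and let $l\in L$. If the image of $\Sigma$ in $C_l$
contains a smooth point, then it contains a node of higher level and a node of lower
level.
\end{lem}
\begin{proof}
Let $q\in\Sigma$ have smooth $l$-th coordinate, and put $\psi=\psi_S\pm F_l$. The spheres
of $W$, and its disks with boundary on cusps of $S$, persist in $W(q)$. Together with (S5)
this shows that $\SFH(W;\rho_p)\neq0$. Filling does not increase the norm, so
$x_W(\psi)\geq x_{W(q)}(\psi)\geq2\psi\cdot h(q)$. Proposition~\ref{prop:norm} gives
$q'\in\Supp E^Z$, with $J(q')=J$ and the same $t_j$ as $p$, such that
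$\psi\cdot h(q')\geq\psi\cdot h(q)$. By (S2), $q'$ lies over $p$. So its $l$-th coordinate
is a node on the required side.
\end{proof}

The highest and lowest points of the image of $\Sigma$ in $C_l$ are therefore nodes. We
call them the \emph{extremal nodes} of $l$. They may coincide.

\subsection{The induction}
\begin{prop}\label{prop:induction}
Consider a stage satisfying {\rm(S1)--(S5)}. Let $\tilde p$ be either $p\in C^S$, or
$(p,\nu)\in C^{S\cup\{l\}}$ for an extremal node $\nu$ of some $l\in L$. If $G$ is
negligible at $\tilde p$, then $J=\emptyset$, and $G_S$, respectively $G_{S\cup\{l\}}$, has
a non-zero direct summand supported at $\tilde p$.
\end{prop}
\begin{proof}
We use induction on $|L|$. If $L=\emptyset$, Lemma~\ref{lem:growth} gives $J=\emptyset$.
Then $p$ is an isolated closed point of $\Supp G$, and we are done. If $L\neq\emptyset$,
the case $\tilde p=p$ follows from the case $\tilde p=(p,\nu)$ by pushing forward. We treat
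the latter, and orient $F_l$ so that $\nu$ is the highest node.

Let $B\subset L$ consist of $l$ and the cusps joined to it by chains, and choose one chain
for each. By \eqref{eq:graph}, $\Sigma$ projects into a curve in $C^B$ which is a graph
over $C_l$. Define $p_0,p_1\in C^{S\cup B}$ over $p$ as follows. The point $p_0$ is the
point of this graph over $\nu$. The point $p_1$ is the generic point of the part of the
graph over the line just below $\nu$. Put $u=t_l$ there, so that $p_1$ specializes to $p_0$
as $u\to\infty$.

\smallskip\noindent\emph{Step 1: the stage at $p_1$.}
Move $B$ from $L$ to the end of $S$, with $l$ first, and replace $p$ by $p_1$. Conditions
(S1) and (S2) hold by the choice of $\nu$. For $i\in B$ we have $t_i=(\tau_iu)^{\pm1}$,
and the monomials $\tau_i$ are distinct by (S4). So (S3) holds as well. Moreover, $G$ is
negligible at $p_1$.

Apply Lemma~\ref{lem:freeze}, and denote the resulting data by $L_1$, $W_1$ and
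$\Sigma_1$. Since $J(p_1)\neq\emptyset$, the induction hypothesis shows that (S5) fails.
There are two possibilities.
\begin{itemize}
\item[(a)] $\Sigma_1=\emptyset$.
\item[(b)] $\Sigma_1\neq\emptyset$, and $\lambda_m$ bounds a disk in $W_1$ for some
$m\in L_1$.
\end{itemize}
In case (b), Proposition~\ref{prop:norm} shows that every point of $\Sigma_1$ has smooth
$m$-th coordinate. The disk then caps off to a sphere, which determines both the level and
the value of this coordinate. So $\Sigma_1$ projects to a single point $y$ of $C_m$. Let
$z$ be its level, and write $t_m=\tau u^{-a}$, where $\tau$ is a monomial in the $t_j$,
$j\in J$.

\smallskip\noindent\emph{Step 2: the stage at $p_0$.}
Return to the original $Z$ and $n$. Move $B$ to $S$ as before, and replace $p$ by $p_0$.
The manifold $W$ is unchanged, and (S2)--(S5) hold. Let $\Sigma_0$ be the fiber over
$p_0$. We claim that in case (b) the cusp $m$ has an extremal node $\nu'$ for this stage
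such that $(p_0,\nu')$ is not a specialization of $(p_1,y)$.

Suppose not. Then the image of $\Sigma_0$ in $C_m$ is a single node, the limit of $y$ as
$u\to\infty$. In particular $a\neq0$. Orient $F_m$ so that $a>0$. This node then has level
$z-\frac12$.

First let $a=1$. Put $\psi=\psi_S+NF_l+F_m$ with $N$ large. By
Proposition~\ref{prop:norm} and (S2),
\[
x_W(\psi)=2\psi_S\cdot h(p)+2Nh(\nu)+2z-1.
\]
For $q\in\Sigma_1$ the same proposition gives
\[
x_{W(q)}(\psi)\geq2\psi\cdot h(q)=x_W(\psi)-N+1 .
\]
Represent $\psi$ in $W$ by a norm-minimizing surface with $N$ boundary curves on $T_l$,
one on $T_m$, and none on the other cusps of $L$. Capping these $N+1$ curves in $W(q)$
would lower its complexity by $N+1$, unless some component becomes a disk or a sphere. So
this must happen, and a disk is excluded by Proposition~\ref{prop:norm}. Suppose that the
resulting sphere has $b$ caps at $l$ and $c\leq1$ caps at $m$, with $b+c>0$. Since
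$\rho_q$ is trivial on it, comparing exponents of $u$ gives $b=ac=c$. The component is
thus an annulus in $W$ joining $\lambda_l$ to $\lambda_m$. This contradicts $m\notin B$.

Now let $a\geq2$. Starting from the stage of Step 1, fill all cusps of $B\cup L_1$ other
than $l$ and $m$, using large constant positive twists. By Serre vanishing, the image
$q=(p,u,y)$ of $\Sigma_1$ lies in the support of the resulting push-forward. Let $W_2$ be
$W(q)$ with the cusp $l$ left unfilled. If $\lambda_l$ bounded a disk in $W_2$, we would
get a sphere in $W(q)$ and a relation $u\,t_m^b=\tau'$, with $\tau'$ a monomial in the
$t_j$, $j\in J$. This would force $ab=1$. So there is no such disk. Arguing as in
Lemma~\ref{lem:nodes}, with $\psi=\psi_S+F_l$, we find a point of the support which lies
over $(p,\nu)$ and has the same value of $t_m$ as $y$. It is the image of a point of
$\Sigma_0$ with smooth $m$-th coordinate. This contradiction proves the claim.

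\smallskip\noindent\emph{Step 3: conclusion.}
Put $p^*=p_0$ in case (a), and $p^*=(p_0,\nu')$ in case (b). Let $C^{S^*}$ be the product
containing $p^*$. Since $p^*$ lies over $(p,\nu)$, $G$ is negligible at $p^*$. Choose a
section $f$ of a line bundle on $C_l$ which has an isolated zero at $\nu$.

Consider a generization of $p^*$ at which $f\neq0$. If it is outside the image of
$\Supp G$, then $G$ is null there. Otherwise it lies over $p_1$, by (S1) and the choice of
$\nu$. By Steps 1 and 2 it is then outside the image of $\Sigma_1$, and
Lemma~\ref{lem:freeze} shows again that $G$ is null there.

By Lemma~\ref{lem:cone}, the cone $K$ of $f^N$ on $G$ is negligible at $p^*$ for large $N$.
With $K$ in place of $G$, the stage at $p_0$ also satisfies (S1). By induction,
$J=J(p_0)=\emptyset$ and $K_{S^*}$ has a non-zero summand supported at the closed point
$p^*$. Its endomorphism algebra is finite-dimensional, so we may take it indecomposable,
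with local endomorphism algebra. Since $K_{S^*}\cong G_{S^*}\oplus G_{S^*}$ near $p^*$, it
is also a summand of $G_{S^*}$. Pushing it forward to $C^{S\cup\{l\}}$ completes the proof.
\end{proof}

\section{$L$-spaces of bounded volume}\label{sec:end}
\subsection{The main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:split}]
Suppose that $Y=M(\mu_1,\dots,\mu_k)$ is a sequence of $L$-spaces with every $\mu_i$
unbounded and $1\leq|\mu_i\cdot\lambda_i|\leq d$. Then $\dim\HF(Y)=|H_1(Y)|$ is bounded. By
Proposition~\ref{prop:model}, $E$ is negligible at every point, with $g=1$.

The stage with $Z=S=\emptyset$ and $G=E$ satisfies (S1)--(S5), because $M$ is irreducible
and contains no essential disks or annuli. Let $X$ be $M$ filled along
$\mu_2,\dots,\mu_k$. By Proposition~\ref{prop:induction}, the object $E^{\{2,\dots,k\}}$
associated with $X$ has a non-zero summand supported at a node.

We translate this into immersed curves \cite{HRW1}. As $\lambda_1$ is null-homologous in
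$X$, the curves of each $\mathrm{Spin}^c$ structure on $X$ lie in a cylinder with core
$\lambda_1$. The cylinder has one puncture at each half-integral level, and the nodes of
$C$ correspond to the horizontal arcs joining each puncture to itself. So there is a
component $\gamma$ which crosses one of these arcs essentially and misses all the others.

When pulled tight, $\gamma$ runs along this arc some number of times. That number is
positive, because a non-zero complex supported at a point has non-zero cohomology. Each
run meets a given lift of $\mu_1$ once, and these intersections contribute to one
$\mathrm{Spin}^c$ structure on $Y$. As $Y$ is an $L$-space, there is exactly one run and
the local system has rank one. Thus $\gamma$ is a horizontal circle with at least one
additional complete turn around the puncture.

Now compute $\HFK$ of the core of the filling by intersecting with arcs of slope $\mu_1$
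\cite[Section 4]{HRW2}. The first complete turn gives generators $x_0,x_1,x_2$. A bigon
from $x_0$ to $x_1$ covers one basepoint once, and a bigon from $x_1$ to $x_2$ covers the
other basepoint once. No other such bigon starts at $x_0$, since on its other side $\gamma$
leaves the puncture horizontally. Hence one of $d^{1,0}d^{0,1}x_0$ and $d^{0,1}d^{1,0}x_0$
equals $x_2$ and the other is zero, where $d^{1,0}$ and $d^{0,1}$ are the maps on $\HFK$
induced by the length one horizontal and vertical differentials. But these maps commute,
because the full knot Floer differential squares to zero; the same identity is used in
\cite{Ef}. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
Suppose that $Y=M(\mu_1,\dots,\mu_k)$ is a sequence of anisotropic $L$-spaces with
$|H_1(Y)|=d$ and every $\mu_i$ unbounded. By Proposition~\ref{prop:foliation}, the
$\sigma_i$ are constant and the $\ell_{ij}$ vanish. Let $\lambda_i$ be the primitive class
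on the ray of $\sigma_i$. Then $1\leq|\mu_i\cdot\lambda_i|\leq d$, and a multiple of
$\lambda_i$ bounds a surface in $M$.

This surface misses a parallel copy of $\lambda_i$ on $T_i$, so $\lambda_i$ has
self-linking zero in $Y$. Hence $\lambda_i=0$ in $H_1(Y)$. The $\mu_j$ are linearly
independent in $H_1(M;\mathbb Q)$, so the torsion subgroup of $H_1(M)$ injects into
$H_1(Y)$. Thus each $\lambda_i$ is null-homologous in $M$, and we contradict
Theorem~\ref{thm:split}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the theorem of J{\o}rgensen and Thurston \cite{Th}, an infinite set of closed hyperbolic
three-manifolds of bounded volume contains a sequence of fillings of one cusped manifold
$M$ in which every slope tends to infinity. Apply Theorem~\ref{thm:filling}.
\end{proof}

\subsection{Applications}
For $d=1$, Eftekhary's theorem allows us to drop the hyperbolicity assumption.

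\begin{cor}
Up to homeomorphism, only finitely many integer homology sphere $L$-spaces are obtained by
surgery on a given link in a closed oriented three-manifold.
\end{cor}
\begin{proof}
The rank of the fundamental group and the simplicial volume of the surgeries are bounded
by those of the link exterior \cite{Th}. So the number of prime summands is bounded, and
so is the volume of the hyperbolic ones. Each summand is a homology sphere $L$-space. By
\cite{Ef,Ru} and geometrization, it is the Poincar\'e sphere or it is hyperbolic.
Theorem~\ref{thm:main} leaves finitely many possibilities.
\end{proof}

As in \cite{Ef}, there is a consequence for Khovanov homology. The reduced Khovanov
homology of a knot over $\F$ has rank at least the determinant. Equality holds for thin
knots, and in particular for quasi-alternating knots.

\begin{cor}
Fix $t$ and a square-free $d$. Among the knots in $S^3$ which have a diagram with at most
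$t$ twist regions and a hyperbolic branched double cover, only finitely many have
determinant and reduced Khovanov rank both equal to $d$.
\end{cor}
\begin{proof}
The branched double covers are Dehn fillings of finitely many manifolds, so their volumes
are bounded. By the spectral sequence of \cite{OS2}, they are $L$-spaces with $|H_1|=d$.
Theorem~\ref{thm:main} shows that there are finitely many of them. Each is the branched
double cover of only finitely many knots, since by the orbifold theorem the covering
involution is conjugate into its finite isometry group.
\end{proof}

\end{document}
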